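\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Height fluctuations of TASEP on a ring with a slow bond\\ in relaxation time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

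\begin{document}
\maketitle

\begin{abstract}
We consider the totally asymmetric simple exclusion process on a ring of size $L$ in which one bond has rate $r<1$. No exact solution of this model is known, and its stationary measure is not explicit. We prove that at every density strictly outside the phase separation interval of Janowsky and Lebowitz, the slow bond changes the height function at times of order $L^{3/2}$ only by a deterministic shift. The error is $O(L^{1/2-c})$, simultaneously for all initial conditions. Hence the limit laws of the periodic KPZ class, including Liu's law for the stationary ring, hold for every $r\in(0,1)$. The range of densities is optimal except for its endpoints.
\end{abstract}

\section{Introduction}

This paper concerns the totally asymmetric simple exclusion process (TASEP) with $N$ particles on the ring $\Z_L$, in the presence of one slow bond. A particle at site $i$ jumps to $i+1$, if that site is empty, at rate $1$. The only exception is the bond from $0$ to $1$, where the rate is a fixed number $r\in(0,1)$. Let $\eta_i(t)$ be the occupation variables, extended periodically to $i\in\Z$, and let $J_0(t)$ be the number of jumps across the slow bond during $[0,t]$. The height function is defined by
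\begin{equation}
h^{(r)}_t(0)=2J_0(t),\qquad h^{(r)}_t(\ell)-h^{(r)}_t(\ell-1)=1-2\eta_\ell(t),\qquad \ell\in\Z .
\end{equation}
We write $h_t$ for the height function of the homogeneous ring ($r=1$), and we set $\rho=N/L$ and $\mu=1-2\rho$.

The homogeneous ring relaxes in time of order $L^{3/2}$ \cite{GS92,SS}. On this scale its height fluctuates by $L^{1/2}$, with laws that interpolate between the KPZ and the Gaussian behavior. These laws were found by Prolhac \cite{Pro16} and by Baik and Liu \cite{BL18}, and the stationary case was proved by Liu \cite{Liu18}. Multi-point distributions were obtained in \cite{BL19}, and general initial conditions were treated in \cite{BLL}. Recently Aggarwal, Corwin and Schmid \cite{ACS} constructed the periodic directed landscape and proved the convergence of periodic exponential last passage percolation and of periodic ASEP. The limits are expected to be universal. However, all these results concern translation invariant integrable models with explicit stationary measures.

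The ring with a slow bond was introduced by Janowsky and Lebowitz \cite{JL92}, and it has none of these properties. Let $j_*=j_*(r)$ be the limiting current through a slow bond on $\Z$ with the step initial condition. Basu, Sidoravicius and Sly \cite{BSS14} proved that $j_*<1/4$ for every $r<1$. The densities with $\rho(1-\rho)>j_*$ therefore form a nonempty interval, in which the ring separates into two phases. At the remaining densities the slow bond is invisible on the hydrodynamic scale \cite{Sep01}, and on $\Z$ there are invariant measures which are asymptotically Bernoulli \cite{BSS17}. We ask whether the relaxation scale laws survive there. Our main theorem shows that they do.

We run the two processes with the same Poisson clocks. The slow process ignores each ring of the clock at the slow bond with probability $1-r$. Denote by $j_L=N(L-N)/(L(L-1))$ and $j_L^{(r)}$ their stationary currents.

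\begin{thm}\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. Fix $r\in(0,1)$ and $c_1>0$, and suppose that
\begin{equation}\label{eq:density}
c_1\le \rho(1-\rho)\le j_*(r)-c_1 .
\end{equation}
Then for all $L\ge L_0(r,c_1)$ and all $t\ge L^{3/2-c_0}$,
\begin{equation}\label{eq:main}
\EE\,\max_{\eta(0)}\,\max_{\ell\in\Z}\left|\big(h^{(r)}_t(\ell)-2j^{(r)}_Lt\big)-\big(h_t(\ell)-2j_Lt\big)\right|\le L^{1/2-c_0}\left(1+tL^{-3/2}\right).
\end{equation}
The first maximum is over all configurations of $N$ particles, used as the initial condition of both processes.
\end{thm}

\begin{rmk}\label{rmk:sharp}
The threshold $j_*$ cannot be improved. Suppose \eqref{eq:main} held with $\rho(1-\rho)\ge j_*+c_1$. As in the proof of Corollary~\ref{cor:stationary}, the stationary height profile would be within $o(L)$ of a straight line. The bond opposite to the slow one does not feel it during a small multiple of the time $L$, so we would get $j_L^{(r)}=\rho(1-\rho)+o(1)$. But comparison with the step initial condition at the slow bond gives $j_L^{(r)}\le j_*+o(1)$. We do not treat the borderline case $\rho(1-\rho)=j_*$.
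\end{rmk}

The right hand side of \eqref{eq:main} is $o(L^{1/2})$ in the relaxation time scale. Hence, under \eqref{eq:density}, every limit theorem on this scale for finitely many heights of the homogeneous ring holds for the ring with a slow bond, once each process is centered by its own current. The scaling constants do not depend on $r$. This applies to the results of \cite{BL18,BL19,BLL}, and in particular to convergence to the periodic KPZ fixed point. It also applies jointly to several initial conditions driven by the same clocks, which is the setting of \cite{ACS}.

As an application we obtain the fluctuations in the stationary state. Set $\chi=\rho(1-\rho)$, fix $\tau>0$ and $\gamma\in\R$, and let
\begin{equation}
t_L=\tau\chi^{-1/2}L^{3/2},\qquad \ell_L=\lfloor \mu t_L+\gamma L\rfloor .
\end{equation}
Theorem 1.1 of \cite{Liu18} states that for the stationary homogeneous ring, $(h_{t_L}(\ell_L)-\mu\ell_L-2\chi t_L)/(-2\sqrt{\chi L})$ converges in law to an explicit continuous distribution function $F_U(x;\tau,\gamma)$.

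\begin{cor}\label{cor:stationary}
Assume \eqref{eq:density}, and start the ring with a slow bond from its stationary measure. Then for every $x\in\R$,
\begin{equation}
\lim_{L\to\infty}\prob\left(\frac{h^{(r)}_{t_L}(\ell_L)-\mu\ell_L-2j_L^{(r)}t_L}{-2\sqrt{\chi L}}\le x\right)=F_U(x-\tau;\tau,\gamma).
\end{equation}
Moreover, $(h_0^{(r)}(\lfloor yL\rfloor)-\mu yL)/(2\sqrt{\chi L})$, $0\le y\le1$, converges to a standard Brownian bridge.
\end{cor}

The difficulty can be seen as follows. The height is the cost of an optimal path, which follows a characteristic line of speed $\mu$. In time $L^{3/2}$ this path passes the slow bond about $L^{1/2}$ times, and each passage saves a random amount of order one. The total is comparable to the fluctuations themselves. We therefore need a law of large numbers for the savings along a path which is itself chosen to exploit them. Our proof gives $0\le j_L-j_L^{(r)}\le L^{-1+o(1)}$. We expect that $L(j_L-j_L^{(r)})$ converges, but we neither prove nor use this.

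We switch the slow bond on from the last time to the first, so that the past is always homogeneous. The main tool is a class of laws, whose log-densities with respect to the uniform measure are Lipschitz in the height function. This class is preserved by the homogeneous dynamics, and it approximates arbitrary data. Within it, the law of the height near an optimal path can be computed by the reflection principle.

Several ingredients come from earlier work. The paths we use are those of the Poisson-avoiding metric of \cite{DV}. The comparison of a ring with a line inside a tube is in the spirit of \cite{BL16,SS}. Trapping a profile between two stationary ones is the method of \cite{CP,BBS}. The comparison of two dynamics through a common reference measure appears in \cite{QS}, and the local environment of a geodesic in the homogeneous model was studied in \cite{MSZ}.

The paper is organized as follows. Section~\ref{sec:formula} gives the variational formula and states some a priori estimates. Section~\ref{sec:stability} proves a stability property near the minimizer, and Section~\ref{sec:mean} computes the mean effect of the slow bond. Theorem~\ref{thm:main} and Corollary~\ref{cor:stationary} are proved in Section~\ref{sec:proof}. The a priori estimates are proved in Appendix~\ref{sec:appendix}.

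\section{A variational formula of the height function}\label{sec:formula}

\subsection{Paths and pairings}

Let $\Pi$ be a Poisson process of intensity $1$ on $\Z_L\times\R$. Mark each point of $\Pi$ on $\{0\}\times\R$ independently with probability $1-r$, and lift everything periodically to $\Z\times\R$. The columns $x\in L\Z$ are called \emph{slow}.

A \emph{path} $\pi$ from $(y,s)$ to $(x,t)$ consists of nearest neighbors $y=x_0,\dots,x_k=x$ and times $s=t_0\le\dots\le t_{k+1}=t$. Its \emph{cost} is $k$. It \emph{visits} the sets $\{x_i\}\times[t_i,t_{i+1}]$, and it \emph{hits} the points of $\Pi$ in $\{x_i\}\times(t_i,t_{i+1}]$. Let $n(\pi)$ be the number of points hit. A $P$-path hits no point, and a $Q$-path hits only marked points. For $\cA\subset\R$, a $Q^\cA$-path hits only marked points with times in $\cA$. We denote the minimal costs by $P(y,s;x,t)$, $Q(y,s;x,t)$ and $Q^\cA(y,s;x,t)$. A point can be avoided by a detour of cost $2$, so
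\begin{equation}\label{eq:detour}
P(y,s;x,t)\le\cost(\pi)+2n(\pi)\quad\text{for every path $\pi$ from $(y,s)$ to $(x,t)$}.
\end{equation}

A function $f:\Z\to\R$ has \emph{slope} $a$ if $\bar f(x):=f(x)-ax$ is $L$-periodic. It is a \emph{profile} if its increments are $\pm1$. For $f$ of slope $a$, $g$ of slope $-a$, and $K$ any of $P,Q,Q^\cA$, set
\[
K_{s,t}f(x)=\min_y\,[f(y)+K(y,s;x,t)],\qquad K^*_{s,t}g(y)=\min_x\,[K(y,s;x,t)+g(x)],\qquad \pr gf=\min_x\,(f+g)(x).
\]
At a point $(x,t)$ of $\Pi$, the height $h(x)$ is replaced by $\min(h(x-1),h(x+1))+1$. By induction on the points,
\begin{equation}
h_t=P_{0,t}h_0,\qquad h_t^{(r)}=Q_{0,t}h_0 .
\end{equation}
The operators $K_{s,t}$ compose, they satisfy $\pr g{K_{s,t}f}=\pr{K^*_{s,t}g}f$, and they do not increase $\osc(f-f')$, where $\osc=\max-\min$. The law of $\Pi$ is invariant under time reversal. Hence $P^*$ is also a TASEP evolution, run backward in time, and every statement below about forward evolutions has a backward version. By the symmetry $x\to-x$ we assume $\mu>0$.

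\subsection{A priori estimates}

Let $v(a)=(1-a^2)/2$ and $\nu=2j_*$. A slope $a=1-2N'/L$ is \emph{admissible} if $||a|-\mu|\le L^{-0.05}$. By \eqref{eq:density}, admissible slopes are bounded away from $0$ and $\pm1$, and they satisfy $v(a)\le\nu-c_1$.

Constants $c,C$ may depend on $r$ and $c_1$. Fix a small absolute constant $\epsilon>0$ and put $\Lambda=L^\epsilon$. We write $A\prec B$ or $A=\tO(B)$ if $|A|\le\Lambda^{C_0}B$ for large $L$, where $C_0$ is an absolute constant. Only finitely many $C_0$ occur, and we take $\epsilon$ so small that $\Lambda^{C_0}\le L^{10^{-4}}$ for each of them. A quantity $O(e^{-c\Lambda})$ is \emph{negligible}. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All times in the estimates below lie in $[0,L^2]$.

By \eqref{eq:detour}, the effect of the slow bond on any height is at most twice the number of marked points on the ring. Events whose probability is smaller than every power of $L$ can therefore be discarded in expectations, and we do so without comment.

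Consider profiles of a given admissible slope, modulo additive constants. A law on them is \emph{$\lambda$-regular} if its density $W$ with respect to the uniform measure satisfies
\begin{equation}
|\log W(f)-\log W(f')|\le\lambda\osc(f-f')\qquad\text{for all }f,f'.
\end{equation}
We also call a random profile with such a law $\lambda$-regular. We set
\[
\theta=\epsilon/100,\qquad \lambda_0=2L^{-1/2+8\theta},\qquad \lambda_1=L^{-0.08}.
\]

\begin{lm}\label{lm:regular}
\begin{enumerate}[(a)]
\item If $f$ is $\lambda$-regular and independent of $\Pi$, then $P_{0,t}f$ is $\lambda$-regular.
\item For a $\lambda$-regular law, the joint law of any $w\le L/2$ consecutive increments is within a factor $e^{C\lambda w}$ of their law under the uniform measure.
\item For a $\lambda_0$-regular law, the mean of $W^2$ under the uniform measure is at most $e^{C\sqrt\Lambda}$. Hence an event which holds w.o.p.\ for the uniform initial law also holds w.o.p.\ for this law.
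\item Let $\phi$ be $L$-periodic and $\delta$-Lipschitz, with $L^{-1/2}\le\delta\le L^{-0.1}$. For each $\lambda>0$ there is a $\lambda$-regular $f$ such that $\osc(\bar f-\phi)\le(\log L)^2(\delta^{-1}+L\delta^2/\lambda)$ with probability at least $1-e^{-(\log L)^2/2}$.
\end{enumerate}
\end{lm}

In the next two lemmas $f_t=P_{0,t}f_0$, where $f_0$ has an admissible slope $a$ and is independent of $\Pi$.

\begin{lm}\label{lm:geodesic}
Suppose $f_0$ is $\lambda_0$-regular. W.o.p.\ the following hold for all $x,y,s$ and all $0\le u\le L^{3/2}\Lambda^{-6}$.
\begin{enumerate}[(a)]
\item $|\bar f_s(x)-\bar f_s(y)|\le\Lambda|x-y|^{1/2}$.
\item $\bar f_{s+u}(x)-\bar f_s(x-\lfloor au\rfloor)-v(a)u\prec(1+u)^{1/3}$.
\item If $\osc(\tilde f-f_s)\le u^{1/3}$ and $y$ minimizes $\tilde f(y)+P(y,s;x,s+u)$, then $|x-y-au|\le\Lambda^4(1+u)^{2/3}$.
\end{enumerate}
\end{lm}

For a path $\pi$ from $(y,s)$ to $(x,t)$, define its \emph{excess} $e(\pi)=\cost(\pi)-f_t(x)+f_s(y)$. It is additive under concatenation, and it is nonnegative for $P$-paths.

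\begin{lm}\label{lm:gain}
Suppose $f_0$ is $\lambda_1$-regular. W.o.p.\ the following hold for all $s,u\ge0$ and all $Q$-paths $\pi$ of duration $u$.
\begin{enumerate}[(a)]
\item $f_{s+u}(0)-f_s(0)\le(v(a)+o(1))u+C\Lambda^6$.
\item $\cost(\pi)\ge(\nu-o(1))u-C\Lambda^6$.
\item $n(\pi)\le Ce(\pi)+C\Lambda^6(1+u/L)$. In particular, for every $\cA$,
\begin{equation}\label{eq:gain}
0\le f_{s+u}-Q^\cA_{s,s+u}f_s\le C\Lambda^6(1+u/L).
\end{equation}
\end{enumerate}
\end{lm}

For $K\in\{P,Q\}$ define the reduced cost on the ring,
\[
\bar K_{s,t}(y,x)=\min_{x'\in x+L\Z}\big[K(y,s;x',t)-\mu(x'-y)\big]-v(\mu)(t-s).
\]

\begin{lm}\label{lm:shape}
For every sufficiently small $\epsilon>0$, w.o.p., for $K\in\{P,Q\}$, all $x,y,s$, and $L^{1.1}\le u\le L^{3/2}\Lambda^{-6}$,
\[
\bar K_{s,s+u}(y,x)=\frac{\dist(x-y-\mu u,L\Z)^2}{2u}+\tO(u^{1/3}).
\]
\end{lm}

We assume these four lemmas for now. They are proved in Appendix~\ref{sec:appendix}.

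\section{Stability near the minimizer}\label{sec:stability}

In this section we show that the homogeneous dynamics turns a small perturbation of $f$ into a constant near the minimizer of $f+g$. No regularity of $g$ is required.

\begin{prop}\label{prop:stability}
Let $L^{0.99}\le n\le L^{1.27}$ and $h=n^{1/3}L^{-0.02}$. Let $f_0$ be $\lambda_0$-regular of slope $\mu$, let $f_n=P_{0,n}f_0$, and let $g$ be a deterministic function of slope $-\mu$. Put
\[
\cM=\{x\in\Z_L:\ (f_n+g)(x)\le\pr g{f_n}+h\}.
\]
Outside an event of probability $\tO(L^{-0.005})$, the function $P_{0,n}\tilde f-f_n$ is constant on $\cM$ for every profile $\tilde f$ with $\osc(\tilde f-f_0)\le n^{1/3}$.
\end{prop}

\begin{proof}
After perturbing $g$ slightly and replacing $h$ by $h+1$, we may assume that $f+g$ has a unique minimizer $x_*\in\Z_L$ for every profile $f$. Let $w=\lfloor n^{2/3}L^{-0.01}\rfloor$.

\emph{Step 1: the diameter of $\cM$.} Let $I$ consist of $w$ consecutive sites. Let $I^+$ be $I$ together with the $m=\lfloor wL^{-0.01}\rfloor$ steps on each side, and put $k=\lceil h\rceil+1$. Change $k$ randomly chosen up-steps of $f_n$ among the $m$ steps on the left into down-steps, and do the opposite on the right. This lowers $f_n$ by $2k$ on $I$ and leaves it unchanged outside $I^+$. If $\cM$ met $I$, then the new minimizer lies in $I^+$.

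W.o.p.\ the numbers $u_1,u_2$ of up-steps on the two sides are within $\Lambda\sqrt m$ of $(1-\rho)m$. In that case
\[
\binom m{u_1}\binom m{u_2}\Big/\binom m{u_1-k}\binom m{u_2+k}=1+O(\Lambda k/\sqrt m)=1+\tO(L^{-0.01}).
\]
The density of $f_n$ changes by a factor at most $e^{2k\lambda_0}$, by Lemma~\ref{lm:regular}(a). Hence, up to a negligible term,
\[
\prob(\cM\cap I\ne\emptyset)\le(1+\tO(L^{-0.01}))\,\prob(x_*\in I^+).
\]
Sum this over the $L$ translates of $I$. The right hand side becomes $w(1+\tO(L^{-0.01}))$. At least $w$ translates meet $\cM$, and at least $2w$ do so if the diameter of $\cM$ is $w$ or more. Thus
\begin{equation}\label{eq:diam}
\prob(\operatorname{diam}\cM\ge w)\prec L^{-0.01}.
\end{equation}

\emph{Step 2: comparison with two stationary profiles.} Let $\delta$ be the multiple of $2/L$ nearest to $\Lambda^5n^{-1/3}$. We use the following description of the two-species TASEP \cite{Ang,FM}. Let $f$ and $\xi$ be independent uniform profiles of slopes $\mu$ and $\mu+\delta$. Delete the particle of $f$ at $z$ if and only if
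\begin{equation}\label{eq:queue}
(f-\xi)(y)<(f-\xi)(z-1)\qquad\text{for all }y\ge z,
\end{equation}
and call the resulting profile $f^+$. Then $f^+$ is uniform of slope $\mu+\delta$, and the law of $(f,f^+)$ is stationary when both profiles are run with the same clocks. (In the language of \cite{FM}, the particles of $\xi$ are the arrivals of a queue which runs from right to left, those of $f$ are the services, and \eqref{eq:queue} describes the unused services.) The mirror image of this construction gives $f^-$, of slope $\mu-\delta$. We construct $f_0^\pm$ from $f_0$ in this way and set $f_n^\pm=P_{0,n}f_0^\pm$.

Write $\nabla f(x)=f(x)-f(x-1)$. We claim that w.o.p., for all $\tilde f$ as in the statement,
\begin{equation}\label{eq:sandwich}
\nabla f_n^-\le\nabla P_{0,n}\tilde f\le\nabla f_n^+ .
\end{equation}
Take an optimal path for $P_{0,n}\tilde f(x-1)$ and one for $f_n^+(x)$. By Lemmas~\ref{lm:geodesic}(c) and~\ref{lm:regular}(c), the second starts to the left of the first, because $\delta n\gg\Lambda^4n^{2/3}$. So they visit a common point. Exchanging their final parts gives the right inequality in \eqref{eq:sandwich}, and the left one is symmetric. Note that \eqref{eq:sandwich} includes the case $\tilde f=f_0$.

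By \eqref{eq:diam}, \eqref{eq:sandwich} and symmetry, it remains to bound the probability of the event $\mathcal E$ that $\nabla f_n^+\ne\nabla f_n$ at some site within distance $w$ of $x_*$.

\emph{Step 3: the minimizer avoids the deleted particles.} Let $W$ be the density of $f_0$, and put $\tilde W=W(f_n(\cdot+\lfloor\mu n\rfloor))$. By Lemma~\ref{lm:geodesic}(b) and $\lambda_0n^{1/3}\le L^{-0.07}$, we have $W(f_0)\le2\tilde W$ w.o.p. By Lemma~\ref{lm:regular}(c), it is then enough to bound $\EE[\tilde W\one_{\mathcal E}]$ when $f_0$ is uniform. In this case $(f_n,f_n^+)$ is stationary, so it is given by \eqref{eq:queue} with some $\xi$ independent of $f_n$. Also $\EE\tilde W=1$.

Partition $\Z_L$ into intervals $J$ of length between $w$ and $2w$. Fix $J$, let $b$ be its right end plus $w$, and let $R=\lfloor\delta^{-2}\rfloor$. Note that $\delta w\le\sqrt w$. By \eqref{eq:queue} and Lemma~\ref{lm:geodesic}(a), a deletion within distance $w$ of $J$ implies, outside a negligible event,
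\[
B_J=\Big\{\max_{0\le i\le R}\big[(f_n-\xi)(b+i)-(f_n-\xi)(b)\big]\le C\Lambda\sqrt w\Big\}.
\]
Let $\mathcal F$ be generated by the heights $f_n$ outside $(b,b+2R)+L\Z$. Given $\mathcal F$, the remaining heights form a uniform bridge. The event $B_J$ is decreasing in these heights, and the event $A_J=\{x_*\in J\}$ is increasing. The FKG inequality, applied for each $\xi$, gives
\[
\prob(A_J\cap B_J\mid\mathcal F)\le\prob(A_J\mid\mathcal F)\,\prob(B_J\mid\mathcal F).
\]

W.o.p.\ the slope of the bridge is $\mu+O(\Lambda R^{-1/2})$. The first $R$ steps of the bridge, and the corresponding steps of $\xi$, have a bounded density with respect to independent steps with the same means. For a nondegenerate walk with steps in $\{-1,0,1\}$ and drift at least $-d$, where $d\ge0$, the maximum over $R$ steps is at most $y$ with probability $O((y+1)(d+R^{-1/2}))$. Therefore, w.o.p.,
\[
\prob(B_J\mid\mathcal F)\prec\delta\sqrt w\prec L^{-0.005}.
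\]

Finally, let $W_J$ be the minimum of $\tilde W$ over the bridges which stay within $\Lambda\sqrt R$ of the straight line. It is $\mathcal F$-measurable. On these bridges $W_J\le\tilde W\le2W_J$, and the other bridges have negligible conditional probability. Up to negligible terms we obtain
\[
\EE[\tilde W\one_{A_J\cap B_J}]\le2\EE[W_J\one_{A_J\cap B_J}]\prec L^{-0.005}\,\EE[W_J\one_{A_J}]\le L^{-0.005}\,\EE[\tilde W\one_{A_J}].
\]
The events $A_J$ are disjoint, so the sum over $J$ is $\tO(L^{-0.005})$.
\end{proof}

\section{Mean effect of the slow bond}\label{sec:mean}

We now consider one block of time $[0,T_1]$. Set
\[
T_1=L^{1.3},\qquad T_2=T_1-L^{1.2},\qquad T_3=T_2-L^{1.27},\qquad M=T_1/L=L^{0.3}.
\]
Cover $\R$ by intervals of length $L/2$ separated by gaps of length $L^{0.99}$, and shift this periodic pattern by an independent uniform amount. The intersections $\cA_1,\cA_2,\dots$ of the intervals with $[0,T_3]$ are called \emph{slabs}. There are at most $3M$ of them, and we let $\cA$ be their union.

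\begin{prop}\label{prop:block}
There is a number $\kappa=\kappa(L,N,r)$, with $0\le\kappa\prec1$, such that the following holds. If $f$ is $\lambda_0$-regular of slope $\mu$, and $g$ is a deterministic function of slope $-\mu$ with $\osc\bar g\le L^{0.51}$, then
\begin{equation}\label{eq:block}
\EE\left[\pr g{P_{0,T_1}f}-\pr g{Q^\cA_{0,T_1}f}\right]=\kappa M+\tO(ML^{-0.002}).
\end{equation}
\end{prop}

The point is that $\kappa$ depends neither on $g$ nor on the law of $f$. Throughout this section $f_t=P_{0,t}f$ and $f^j_t=Q^{\cA_j}_{0,t}f$. By \eqref{eq:gain}, w.o.p.\ $0\le f_t-f^j_t\le C\Lambda^6$ for all $j$ and $t$.

\subsection{Reduction to single slabs and regular terminal data}

\begin{lm}\label{lm:reduction}
There is a $\lambda_1$-regular profile $g'$ of slope $-\mu$, independent of $f$, $\Pi$ and $\cA$, such that the left hand side of \eqref{eq:block} equals
\[
\EE\sum_jG_j+\tO(ML^{-0.005}),\qquad G_j=\pr{g'}{f_{T_2}}-\pr{g'}{f^j_{T_2}}.
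\]
\end{lm}

\begin{proof}
We use the following observation twice. If $f-\tilde f$ is equal to a constant on a set containing the minimizers of $f+g$ and of $\tilde f+g$, then $\pr gf-\pr g{\tilde f}$ equals that constant.

Let $s_j$ be the right end of $\cA_j$ plus $L^{0.99}$. Put $g^P_s=P^*_{s,T_1}g$ and $g^\cA_s=(Q^\cA)^*_{s,T_1}g$. Switching on the slabs from the last to the first, we write the random variable in \eqref{eq:block} as
\[
\sum_j\Big(\pr{g^\cA_{s_j}}{f_{s_j}}-\pr{g^\cA_{s_j}}{f^j_{s_j}}\Big).
\]
Fix $j$ and write $s=s_j$. Let $x$ minimize $f_s+g_s^\cA$ or $f^j_s+g_s^\cA$. Since $g^\cA_s\le g^P_s$,
\[
(f_s+g_s^\cA)(x)\le\pr{g^P_s}{f_s}+C\Lambda^6=\pr g{f_{T_1}}+C\Lambda^6 .
\]
Hence an optimal path $\pi$ for $g_s^\cA(x)$ has $e(\pi)\le C\Lambda^6$, and Lemma~\ref{lm:gain}(c) gives $n(\pi)\prec M$. By \eqref{eq:detour},
\[
(f_s+g_s^P)(x)\le\pr{g_s^P}{f_s}+\tO(M).
\]
The same bound holds for the minimizers of $f_s+g_s^P$ and $f_s^j+g_s^P$. Apply Proposition~\ref{prop:stability} to the gap preceding $s$, with $n=L^{0.99}$, $h=L^{0.31}$ and the independent function $g_s^P$. Outside an event of probability $\tO(L^{-0.005})$, we may replace $g_s^\cA$ by $g_s^P$ in the $j$-th term. The term then equals
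\begin{equation}\label{eq:single}
\pr{g^P_{T_2}}{f_{T_2}}-\pr{g^P_{T_2}}{f^j_{T_2}} .
\end{equation}

Next let $u=L^{1.2}$. By Lemma~\ref{lm:shape}, the function $\bar g^P_{T_2}$ is w.o.p.\ within $\tO(L^{0.4})$, up to a constant, of
\[
\phi(y)=\min_x\left[\bar g(x)+\frac{\dist(x-y-\mu u,L\Z)^2}{2u}\right].
\]
At the minimizing $x$ the distance is $O(\sqrt{uL^{0.51}})$. Thus $\phi$ is Lipschitz with constant $CL^{-0.345}$. Lemma~\ref{lm:regular}(d) provides an independent $\lambda_1$-regular $g'$ with $\osc(g'-g^P_{T_2})\prec L^{0.4}$.

Apply Proposition~\ref{prop:stability} to the interval $[T_3,T_2]$ and the function $g'$. Here $n=L^{1.27}$ and $h\ge L^{0.403}$. Outside an event of probability $\tO(L^{-0.005})$, the quantity \eqref{eq:single} equals $G_j$. All the terms are $\tO(1)$ w.o.p., and there are at most $3M$ of them.
\end{proof}

\subsection{The local law at a minimizer}

Set $w_1=\lfloor L^{0.005}\rfloor$, $w_2=\lfloor L^{0.01}\rfloor$ and $w_3=\lfloor L^{0.04}\rfloor$. For profiles $f,g$ of slopes $\mu,-\mu$, let
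\[
S(z)=\tfrac12\big[(f+g)(z)-(f+g)(0)\big],
\]
and let $\omega$ denote the increments of $f$ and $g$ on $[-w_2,w_2]$. We write $\bE$ for the expectation under which all these increments are independent, with means $\mu$ and $-\mu$ respectively. Under $\bE$, the process $S$ is a symmetric walk with steps in $\{-1,0,1\}$.

\begin{lm}\label{lm:local}
Let $f$ and $g$ be independent and $\lambda_1$-regular. There is a number $\Theta\ge0$, depending on their laws, with the following property. For every function $X(\omega)\in[0,1]$ and every integer valued function $k(\omega)$ with $|k|\le2w_2$, up to a negligible term,
\[
\EE\big[X;\ S(z)>k\text{ for }w_2\le z\le L-w_2\big]=(1+\tO(L^{-0.01}))\,\Theta\,\bE\big[X\,(S(w_2)-k)_+(S(-w_2)-k)_+\big].
\]
\end{lm}

\begin{proof}
Condition on the heights of $f$ and $g$ at $0$ and outside $(-w_3,w_3)$. By regularity, the conditional law is within a factor $e^{C\lambda_1w_3}=1+O(L^{-0.04})$ of the law of four independent uniform bridges of length $w_3$. Let $\mathcal T$ be the event that the total increment of each bridge is within $\Lambda\sqrt{w_3}$ of its mean. It holds w.o.p.\ by Lemma~\ref{lm:regular}(b). On $\mathcal T$, the probability of each value of $\omega$ is its $\bE$-probability times $1+O(\Lambda w_2/\sqrt{w_3})=1+\tO(L^{-0.01})$.

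Fix $\omega$ as well, and consider the interval $[w_2,w_3]$, of length $w$. Let $a=S(w_2)-k$ and $b=S(w_3)-k$, and suppose both are positive. Let $u_1,u_2$ be the numbers of up-steps of $f$ and $g$ in this interval, so that $u_1+u_2-w=b-a$. Before the first visit of $S$ to $k$, exchange the pairs of steps $(+,+)$ and $(-,-)$. This reflection shows that $S$ visits $k$ with probability
\[
\frac{\binom w{u_1+a}\binom w{u_2+a}}{\binom w{u_1}\binom w{u_2}}=\prod_{i=1}^a\left(1-\frac{b-a+2i-1}{u_1+i}\right)\left(1-\frac{b-a+2i-1}{u_2+i}\right).
\]
The logarithm of the product is $-ab(u_1^{-1}+u_2^{-1})+O(a(a+b)^2w^{-2})$. We have $a\le3w_2$ and $b\prec\sqrt{w_3}$. Therefore $S$ stays above $k$ with probability
\[
\frac{ab}{\chi w_3}\,(1+\tO(L^{-0.01})).
\]
The same holds on $[-w_3,-w_2]$. This proves the formula with $\Theta$ replaced by $\Theta(k)$ inside the expectation $\bE$, where
\[
\Theta(k)=(\chi w_3)^{-2}\,\EE\big[(S(w_3)-k)(S(-w_3)-k);\ S(z)>k\text{ for }w_3\le z\le L-w_3;\ \mathcal T\big].
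\]

Now condition on $g$ and on $f$ outside $(-w_3,w_3)$. Raising $f(0)$ by $2k$ lowers $S$ by $k$ outside this window. In the range allowed by $\mathcal T$, it changes the conditional probability of the value $f(0)$ by a factor $1+\tO(L^{-0.01})$. The change of the event $\mathcal T$ has a negligible effect. So $\Theta(k)=(1+\tO(L^{-0.01}))\Theta(0)$ up to a negligible term, and we take $\Theta=\Theta(0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:block}}

Let $g'$ be as in Lemma~\ref{lm:reduction}, and put $g_t=P^*_{t,T_2}g'$ and $g^j_t=(Q^{\cA_j})^*_{t,T_2}g'$. For each $t$, the profiles $f_t$ and $g_t$ are independent and $\lambda_1$-regular. Let $S$ and $\Theta_t$ be the corresponding objects of Lemma~\ref{lm:local}. Note that $\Theta_t$ does not depend on $\cA$. We first find the integral of $\Theta_t$, and then we express $\EE G_j$ through it.

\emph{Step 1: the integral of $\Theta_t$.} Let $\pi_*$ be an optimal path for $\pr{g'}{P_{0,T_2}f}$. At each time $t$, its position $\pi_*(t)$ minimizes $f_t+g_t$. Let $m=\min_{|z|\le w_2}S(z)$. The event $\{\pi_*(t)\in[-w_2,w_2]+L\Z\}$ lies between the two events of Lemma~\ref{lm:local} with $X=1$ and with $k=m$ and $k=m-1$. By the invariance principle,
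\[
\alpha:=\bE\big[(S(w_2)-m)(S(-w_2)-m)\big]\ge cw_2 .
\]
Replacing $m$ by $m-1$ changes this expectation by $O(\sqrt{w_2})$. Hence, up to a negligible term,
\[
\prob\big(\pi_*(t)\in[-w_2,w_2]+L\Z\big)=(1+\tO(L^{-0.005}))\,\alpha\,\Theta_t .
\]
In particular $\Theta_t\le C$.

By Lemma~\ref{lm:geodesic}(c), w.o.p.\ the displacement of $\pi_*$ over every time interval of length $u$ is $\mu u+\tO((1+u)^{2/3})$. So $\pi_*$ passes $\mu T_3/L+O(1)$ slow columns during $[0,T_3]$. At each complete passage it spends the time $2w_2/\mu+\tO(w_2^{2/3})$ within distance $w_2$ of the column. Since $T_3=T_1(1+O(L^{-0.03}))$, we conclude that
\begin{equation}\label{eq:Theta}
\int_0^{T_3}\Theta_t\,\dd t=\frac{2w_2}{\alpha}\,M\,(1+\tO(L^{-0.003})).
\end{equation}

\emph{Step 2: a formula for $\EE G_j$.} Restore the marked points of $\cA_j$ one at a time, in increasing order of time. Restoring $(0,t)$ raises the pairing by $2$ if $0$ is the unique minimizer in $\Z_L$ of $f_{t-}+g^j_t$, since $f_{t-}$ then has a local minimum at $0$. Otherwise it has no effect. The Mecke formula gives
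\begin{equation}\label{eq:Mecke}
\EE[G_j\mid\cA]=2(1-r)\int_{\cA_j}p_t\,\dd t,\qquad p_t=\prob\big(S(z)-D(z)>-D(0)\text{ for all }z\notin L\Z\ \big|\ \cA\big),
\end{equation}
where $D=(g_t-g_t^j)/2$. By the backward version of \eqref{eq:gain}, w.o.p.\ $0\le D\le H$, where $H=\lceil C\Lambda^6\rceil$.

We claim that $D$ is a local quantity near $0$. Let $|z|\le w_1$ and suppose $D(z)>0$. Cut an optimal path for $g_t^j(z)$ at its last visit $(iL,s)$ to a slow column with $s\in\cA_j$. The remainder is a $P$-path. So the first part has cost less than $g_t(z)-g_s(iL)$, which by Lemma~\ref{lm:gain}(a) is at most
\[
w_1+\mu|i|L+(v(\mu)+o(1))(s-t)+C\Lambda^6 .
\]
On the other hand, its cost is at least $|i|L-w_1$. Since $s-t\le L/2$ and $v(\mu)\le1-\mu$, this forces $i=0$. Then Lemma~\ref{lm:gain}(b) and $v(\mu)\le\nu-c_1$ give $s-t\le C_1w_1$ for a constant $C_1$.

Call $t\in\cA_j$ \emph{interior} if $t':=t+C_1w_1\in\cA_j$. For such $t$ we have shown that w.o.p.
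\begin{equation}\label{eq:Dlocal}
2D(z)=\max_{t\le s\le t'}\big[g_t(z)-g_s(0)-Q(z,t;0,s)\big]_+,\qquad |z|\le w_1,
\end{equation}
and that only paths within distance $Cw_1$ of $0$ contribute. Let $Y$ be the indicator that $S(z)-D(z)>-D(0)$ for $0<|z|\le w_1$, with $D$ given by \eqref{eq:Dlocal}.

\emph{Step 3: averaging over the clocks.} Suppose first that $g'$ is uniform. Given $g_t$, the process $(g_s)_{s\ge t}$ is then a TASEP with reversed jumps. Given this trajectory, the clock rings which caused no jump form a Poisson process on the bonds and times where no jump was possible, and the marks are independent. Information travels at a finite speed in this description, and $w_2\gg w_1$. Therefore $\EE[Y\mid f_t,g_t]=X(\omega)$ up to a negligible term, for a function $X\in[0,1]$ which depends only on $L$, $N$ and $r$.

For our $\lambda_1$-regular $g'$, the conditional law given $g_t$ is the one just described, reweighted by the density of $g_{t'}$. This density is $\lambda_1$-regular, and $\osc(g_{t'}-g_t)$ is at most twice the largest number of rings of one of the reversed clocks during $[t,t']$. That number has Poisson tails. Hence the normalized weight is $1+O(\lambda_1w_1)$, except on an event which is negligible under both laws. So in our case, up to a negligible term,
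\begin{equation}\label{eq:X}
\EE[Y\mid f_t,g_t]=(1+O(L^{-0.07}))\,X(\omega).
\end{equation}

\emph{Step 4: evaluation of $p_t$.} Let $t$ be interior. Since $0\le D\le H$, the event in \eqref{eq:Mecke} implies that $Y=1$ and $S>-H$ everywhere. Conversely, it holds if $Y=1$ and $S(z)>H$ for $w_1\le z\le L-w_1$. Define
\begin{align*}
U&=(S(w_2)+H)(S(-w_2)+H)\,\one\{S>-H\text{ on }[-w_2,w_2]\},\\
U'&=(S(w_2)-H)(S(-w_2)-H)\,\one\{S>-H\text{ on }[-w_2,w_2],\ S(z)>H\text{ for }w_1\le|z|\le w_2\}.
\end{align*}
By \eqref{eq:X} and Lemma~\ref{lm:local} with $k=\pm H$, the probability $p_t$ lies between $\Theta_t\bE[XU']$ and $\Theta_t\bE[XU]$, up to factors $1+\tO(L^{-0.01})$ and negligible terms.

We have $0\le U'\le U$. Optional stopping gives $\bE U=H^2$ and
\[
\bE U'=\bE\big[(S(w_1)-H)_+;\ S>-H\text{ on }[0,w_1]\big]^2\ge\big(H-CH^2w_1^{-1/2}\big)^2 .
\]
Here we used that $S$ stays above $-H$ for $w_1$ steps with probability $O(Hw_1^{-1/2})$. Thus $\bE[U-U']\prec L^{-0.0025}$. With $\beta=\bE[XU]\le H^2$ we obtain, up to a negligible term,
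\[
p_t=\Theta_t\big(\beta+\tO(L^{-0.0025})\big).
\]
If $t\in\cA_j$ is not interior, the upper bound with $X=1$ still gives $p_t\prec\Theta_t$, up to a negligible term.

Each fixed $t\in[0,T_3-C_1w_1]$ is an interior time of some slab with probability $1-O(L^{-0.01})$. The remaining times contribute $\tO(w_1)$. Averaging \eqref{eq:Mecke} over $\cA$, and using \eqref{eq:Theta} and Lemma~\ref{lm:reduction}, we obtain \eqref{eq:block} with
\[
\kappa=4(1-r)\beta w_2/\alpha . \qquad\qed
\]

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first add up the blocks for a regular initial law. Then we pass to all initial conditions.

\subsection{A law of large numbers}

\begin{prop}\label{prop:lln}
Let $f$ be $(\lambda_0/2)$-regular of slope $\mu$. Let $g$ be deterministic of slope $-\mu$, with $\osc\bar g\le L^{0.505}$. Then for $T\le L^{3/2}$,
\[
\EE\left|\pr g{P_{0,T}f}-\pr g{Q_{0,T}f}-\kappa T/L\right|\prec L^{0.499}.
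\]
\end{prop}

\begin{proof}
Tile $\R$ by blocks of length $T_1$, with a uniformly random shift. Place in each block an independent copy of the set $\cA$ of Section~\ref{sec:mean}, and let $\mathcal B$ be the union of these copies. Each fixed time lies outside $\mathcal B$ with probability $O(L^{-0.01})$.

Let $f_t=P_{0,t}f$. An optimal path $\pi$ for $\pr g{Q_{0,T}f}$ has $e(\pi)\le0$, so $n(\pi)\prec L^{1/2}$ w.o.p.\ by Lemma~\ref{lm:gain}(c). The path is independent of $\mathcal B$. Making a detour around each point that it hits at a time outside $\mathcal B$, we find
\[
0\le\EE\big[\pr g{Q^{\mathcal B}_{0,T}f}-\pr g{Q_{0,T}f}\big]\prec L^{0.49}.
\]
So it is enough to treat $Q^{\mathcal B}$. Condition on the shift of the blocks, and let $t_0<\dots<t_m$ be their endpoints in $[0,T]$, where $m\le L^{0.2}$. (If there is no endpoint, \eqref{eq:gain} already gives the claim.) Define
\[
g^P_t=P^*_{t,T}g,\qquad g_t^{\mathcal B}=(Q^{\mathcal B})^*_{t,T}g,\qquad G(t)=\pr{g_t^P}{f_t}-\pr{g_t^{\mathcal B}}{f_t}.
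\]
We must estimate $G(0)$. By \eqref{eq:gain}, w.o.p.\ $G(t)\prec L^{1/2}$ for all $t$, and both $G(t_m)$ and $G(0)-G(t_0)$ are $\tO(M)$.

We also have $\osc\bar g_t^{\mathcal B}\le L^{0.51}$ w.o.p. Indeed, let $\hat g$ be a uniform profile of slope $-\mu$. The evolution does not increase $\osc(g-\hat g)$. By \eqref{eq:gain} and Lemma~\ref{lm:geodesic}(a), the evolution of $\hat g$ stays within $\tO(L^{1/2})$ of a straight line.

Put $Z_k=G(t_k)-\kappa M(m-k)$ and $\Delta_k=Z_{k-1}-Z_k$. Then
\[
\Delta_k=\pr{g^{\mathcal B}_{t_k}}{P_{t_{k-1},t_k}f_{t_{k-1}}}-\pr{g^{\mathcal B}_{t_k}}{Q^{\mathcal B}_{t_{k-1},t_k}f_{t_{k-1}}}-\kappa M\prec M\quad\text{w.o.p.}
\]
Let $\tilde Z_k$ be obtained from $Z_k$ by replacing $f_{t_k}$ with $f_{t_{k-1}}(\cdot-\lfloor\mu T_1\rfloor)$, and then truncating at $\pm B$. We choose $B=\tO(L^{1/2})$, $B\ge L^{1/2}$, so large that w.o.p.\ the truncation has no effect. By Lemma~\ref{lm:geodesic}(b), w.o.p.\ $Z_k-\tilde Z_k\prec T_1^{1/3}\le L^{0.434}$.

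Condition on the clocks and on $\mathcal B$ after time $t_k$. Then $\tilde Z_k$ is a function of $f_{t_{k-1}}$ which is $1$-Lipschitz with respect to $\osc$. The law of $f_{t_{k-1}}$ is $(\lambda_0/2)$-regular. After reweighting by $2+\tilde Z_k/B$ it is still $\lambda_0$-regular. Proposition~\ref{prop:block}, applied to both laws, gives
\[
\EE[\tilde Z_k\Delta_k]\prec BML^{-0.002}.
\]
Therefore
\[
\EE Z_0^2=\EE Z_m^2+\sum_{k=1}^m\EE\big[2Z_k\Delta_k+\Delta_k^2\big]\prec L^{0.2}\big(L^{0.798}+L^{0.734}+L^{0.6}\big)\prec L^{0.998}.
\]
Since $\kappa Mm=\kappa T/L+\tO(M)$, the proposition follows.
\end{proof}

\subsection{All initial conditions}

Let $L^{3/2-\theta}\le T\le L^{3/2}$. We show that
\begin{equation}\label{eq:kernel}
\EE\max_{x,y}\left|\bar P_{0,T}(y,x)-\bar Q_{0,T}(y,x)-\kappa T/L\right|\le CL^{1/2-\theta/2}.
\end{equation}
Put $u=L^{3/2-3\theta}$ and $\delta=L/u$. We use Lemma~\ref{lm:shape} with a value of $\epsilon$ which is small compared with $\theta$, on the first and the last $u$ units of time. Outside an event whose probability is smaller than every power of $L$, each of $\bar P_{0,T}$ and $\bar Q_{0,T}$ is then within $CL^{1/2-\theta/2}$ of a function which is $\delta$-Lipschitz in each variable. Hence, with $\phi_y(z)=\delta\dist(z-y,L\Z)$,
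\begin{equation}\label{eq:wedge}
\bar K_{0,T}(y,x)=\min_{y',x'}\big[\phi_y(y')+\bar K_{0,T}(y',x')+\phi_x(x')\big]+O(L^{1/2-\theta/2}),\qquad K\in\{P,Q\}.
\end{equation}

Fix $x$ and $y$. By Lemma~\ref{lm:regular}(d) there is a $(\lambda_0/2)$-regular $f$ with $\osc(\bar f-\phi_y)\le L^{1/2-\theta}$, again outside an event of that kind. Take $g$ with $\bar g=\phi_x$, so that $\osc\bar g\le L^{1/2+3\theta}$. Up to a constant which is the same for $P$ and $Q$, the minimum in \eqref{eq:wedge} is within $L^{1/2-\theta}$ of $\pr g{K_{0,T}f}$.

Now let $x$ and $y$ range over a grid of spacing $L^{1-4\theta}$. There are $O(L^{8\theta})$ pairs, and the errors in Proposition~\ref{prop:lln} add up to $\tO(L^{0.499+8\theta})$ in expectation. Moving to the nearest grid points costs $\delta L^{1-4\theta}+O(L^{1/2-\theta/2})$. This proves \eqref{eq:kernel}.

The reduced costs compose by taking the minimum over the intermediate point, so errors in the maximum norm add up. Splitting a longer time into intervals of length between $L^{3/2}/2$ and $L^{3/2}$, we bound the left hand side of \eqref{eq:kernel} by $CL^{1/2-\theta/2}(1+TL^{-3/2})$ for all $T\ge L^{3/2-\theta}$. Moreover,
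\[
\bar h_t(x)=v(\mu)t+\min_y\big[\bar h_0(y)+\bar P_{0,t}(y,x)\big],
\]
and the same formula with $\bar Q$ gives $\bar h_t^{(r)}$. Therefore
\[
\EE\max_{\eta(0)}\max_\ell\left|h_t(\ell)-h_t^{(r)}(\ell)-\kappa t/L\right|\le CL^{1/2-\theta/2}(1+tL^{-3/2}),\qquad t\ge L^{3/2-\theta}.
\]
Divide by $t$ and let $t\to\infty$ with $L$ fixed. This gives $|2(j_L-j_L^{(r)})-\kappa/L|\le CL^{-1-\theta/2}$. Theorem~\ref{thm:main} follows with $c_0=\theta/3$. \qed

\subsection{Proof of Corollary~\ref{cor:stationary}}

Start both processes at time $-L^{3/2+c_0/2}$ from the same configuration, drawn from the stationary measure of the ring with a slow bond. The slow process is then stationary. The homogeneous ring has mixing time $O(L^{3/2})$ when $\rho$ is bounded away from $0$ and $1$ \cite{SS}. So its law at time $0$ is within $o(1)$ of the uniform measure in total variation. We apply Theorem~\ref{thm:main} at times $0$ and $t_L$ and subtract. For $t\in\{0,t_L\}$ we get
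\[
L^{-1/2}\max_\ell\left|\big(h_t^{(r)}(\ell)-h_0^{(r)}(0)-2j_L^{(r)}t\big)-\big(h_t(\ell)-h_0(0)-2j_Lt\big)\right|\to0\qquad\text{in probability}.
\]
The case $t=0$ gives the Brownian bridge. The case $t=t_L$ gives the first claim, by Liu's theorem and because $(j_L-\chi)t_L/\sqrt{\chi L}\to\tau$. \qed

\appendix
\section{Proof of the a priori estimates}\label{sec:appendix}

\subsection{Proof of Lemma~\ref{lm:regular}}

(a) The time reversal of the stationary TASEP is the TASEP with reversed jumps. So the density at time $t$, evaluated at $f$, is the mean of $W$ at the profile obtained from $f$ by running the reversed process for time $t$. Two such processes driven by the same clocks do not increase $\osc(f-f')$.

(b) Fix two values of the $w$ increments. The corresponding conditional uniform measures can be coupled so that they differ in at most $2w$ increments. Then $\osc(f-f')\le Cw$.

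(c) Under the uniform measure, $\osc\bar f/\sqrt L$ has Gaussian tails. By Markov's inequality there is $f'$ with $\osc\bar f'\le C\sqrt L$ and $W(f')\le2$. Hence $W(f)\le2\exp(\lambda_0\osc\bar f+C\lambda_0\sqrt L)$. Since $\lambda_0^2L\le C\sqrt\Lambda$, the bound on the mean of $W^2$ follows. The last assertion is the Cauchy--Schwarz inequality.

(d) Take $W$ proportional to $\exp(-\lambda\osc(\bar f-\phi))$. Cut the ring into $O(L\delta^2)$ intervals of length comparable to $\delta^{-2}$. Prescribe $f$ at their endpoints so that $\bar f-\phi$ is constant there up to $O(1)$. Each prescribed increment deviates from its mean by $O(\delta^{-1})$. By the local limit theorem, this event has uniform probability at least $\exp(-CL\delta^2\log L)$. Given it, $\osc(\bar f-\phi)\le\delta^{-1}\log L$ with probability at least $1/2$. Thus the normalizing constant $\mathcal Z$ is at least $\exp(-C(L\delta^2+\lambda\delta^{-1})\log L)$. The claim follows from $\prob(\osc(\bar f-\phi)\ge y)\le e^{-\lambda y}/\mathcal Z$. \qed

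\subsection{Comparison with TASEP on the line}

Let $d(z,u)$ be the minimal cost from $(0,0)$ to $(z,u)$ for independent clocks of rate $1$ on $\Z$. This is the height function of TASEP with the step initial condition. Its limit shape \cite{Rost} is
\[
\varphi(z,u)=\max_{|a|\le1}\,[az+v(a)u].
\]
For each $b<1$, the moderate deviation bounds for exponential last passage percolation (\cite{BFP}; see \cite[Theorem 13.2]{BSS14}) read, in terms of heights,
\begin{equation}\label{eq:tail}
\prob\left(|d(z,u)-\varphi(z,u)|\ge y(1+u)^{1/3}\right)\le Ce^{-cy},\qquad |z|\le bu,\ y\ge0 .
\end{equation}

We also need a cruder bound. Let $F$ be a minimal cost over a time $u$ on $\Z$, for any clock rates at most $1$. Adding a point increases $F$ by at most $2$. At each time it can do so on only one column, the one occupied by a fixed optimal path. Hence the squared increment has integral at most $4u$. The Bernstein inequality for Poisson functionals \cite[Proposition 3.1]{Wu} gives
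\begin{equation}\label{eq:conc}
\prob\left(|F-\EE F|\ge y(1+u)^{1/2}\right)\le Ce^{-cy}.
\end{equation}
By subadditivity, $\EE d(z,u)\ge\varphi(z,u)\ge u/2$. For the same reason, when column $0$ has rate $r$, the mean minimal cost from $(0,0)$ to $(0,u)$ is at least $\nu u$.

Minimal costs increase when the time interval is enlarged. So estimates which hold w.o.p.\ at integer times extend to real times, with an error $O(1)$. We use this together with union bounds over polynomially many endpoints.

Fix $a_0<1$, depending only on $c_1$, such that all admissible slopes satisfy $|a|\le a_0-c$.

\begin{lm}\label{lm:tube}
W.o.p., for all $|a|\le a_0$, all $y,z,s$, and $0\le u\le L^{3/2}\Lambda^{-6}$,
\[
P(y,s;y+z,s+u)-az-v(a)u\ge-\Lambda^3(1+u)^{1/3}.
\]
If $|z-au|\le1$, the left hand side is also at most $\Lambda^3(1+u)^{1/3}$.
\end{lm}

\begin{proof}
Call $\cost(\pi)-az-v(a)u$ the reduced cost of a path with displacement $z$ and duration $u$. It is additive under concatenation. We have
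\[
\psi:=\varphi(z,u)-az-v(a)u\ge c\,(z-au)^2/(u+|z|).
\]
On the line, use \eqref{eq:tail} when $|z|\le(1+a_0)u/2$. Otherwise use \eqref{eq:conc}, noting that then $\psi\ge c(u+|z|)$. It follows that w.o.p.\ every $P$-path has reduced cost at least
\begin{equation}\label{eq:line}
\psi/2-C\Lambda^2(1+u)^{1/3}.
\end{equation}

A tube of half-width $L/3$ around a straight line contains at most one lift of each point of $\Pi$. Inside it, the periodic clocks have the same law as the clocks on the line. By a union bound over polynomially many tubes, \eqref{eq:line} holds for all periodic $P$-paths which stay within $L/4+1$ of the line of speed $a$ through their starting point.

Cut an arbitrary $P$-path each time it has moved a distance $L/4$ from the line through the previous cut. For each completed piece, $\psi\ge cL^2/(u+L)\ge c\Lambda^6L^{1/2}$, so its reduced cost is positive. Applying \eqref{eq:line} to the last piece gives the lower bound.

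For the upper bound, extend the clocks in one tube to independent clocks on the line. By \eqref{eq:tail}, the optimal path on the line has reduced cost at most $C\Lambda(1+u)^{1/3}$. By \eqref{eq:line} it cannot leave the tube, so it is also a $P$-path for the periodic clocks.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:geodesic}}

By Lemma~\ref{lm:regular}(c), we may assume that $f_0$ is uniform. Part (a) at a fixed time is Hoeffding's inequality. It extends to all times because, by stationarity, the mean number of entrances into the exceptional set is at most $L^3$ times its probability.

Let $\zeta=x-y-au$. Maximizing over the slope in Lemma~\ref{lm:tube}, we get
\[
P(y,s;x,s+u)-a(x-y)-v(a)u\ge c\min(\zeta^2/u,|\zeta|)-\Lambda^3(1+u)^{1/3}.
\]
Compare a general $y$ with $y_0=x-\lfloor au\rfloor$, for which we have the upper bound of Lemma~\ref{lm:tube}. By (a), $|\bar f_s(y)-\bar f_s(y_0)|\le\Lambda(|\zeta|+1)^{1/2}$. Thus a minimizer in (c) satisfies
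\[
c\min(\zeta^2/u,|\zeta|)\le\Lambda(|\zeta|+1)^{1/2}+C\Lambda^3(1+u)^{1/3},
\]
which proves (c). Inserting (c) into the variational formula for $f_{s+u}(x)$ gives (b). \qed

\subsection{Proof of Lemma~\ref{lm:gain}}

Let $u_0=\lceil\Lambda^6\rceil$. It suffices to prove (a) and (b) for $u=u_0$ and integer starting times, without the term $C\Lambda^6$.

For (a), parts (a) and (b) of Lemma~\ref{lm:regular} give $|\bar f_s(-\lfloor au_0\rfloor)-\bar f_s(0)|\le\Lambda\sqrt{u_0}$ w.o.p. Together with the upper bound of Lemma~\ref{lm:tube}, this gives $f_{s+u_0}(0)-f_s(0)\le v(a)u_0+O(\Lambda^5)$.

For (b), a path of cost at most $u_0$ stays in a window of length $2u_0$. It therefore sees the clocks of the line with at most one slow column. Cut it at its first and last visits to that column. By \eqref{eq:conc} and the lower bounds on the means, w.o.p.\ each of the at most three pieces costs at least $\nu$ times its duration minus $C\Lambda\sqrt{u_0}$.

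For (c), group the successive visits of $\pi$ to slow columns into maximal runs of visits to the same column. A run of duration $u'$ hits at most $C(u'+\Lambda)$ points, w.o.p. By (a), (b) and $v(a)\le\nu-c_1$, its excess is at least $cu'-C\Lambda^6$. The parts of $\pi$ outside the runs are $P$-paths, so they have nonnegative excess.

A part which joins two consecutive runs in time at most $L/2$ has cost at least $L$. By (a), its excess is at least
\[
L-|a|L-v(a)L/2-o(L)\ge cL .
\]
This compensates the loss $C\Lambda^6$ of the following run. The number of the other runs is at most $1+2u/L$. Summing, we get $e(\pi)\ge c\,n(\pi)-C\Lambda^6(1+u/L)$. The bound \eqref{eq:gain} follows because $n(\pi)\ge0$. \qed

\subsection{Proof of Lemma~\ref{lm:shape}}

For a lift of $x$, write $z=x-y$ and $\zeta=z-\mu u$. For every $a$,
\begin{equation}\label{eq:parabola}
az+v(a)u-\mu z-v(\mu)u=(a-\mu)\zeta-(a-\mu)^2u/2 .
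\end{equation}
The upper bound follows from $Q\le P$ and Lemma~\ref{lm:tube}, applied with $a=z/u$ to the lift with $|\zeta|\le L/2$.

For the lower bound it is enough to consider $Q$. Take any lift, and let $\zeta'$ be the point of $[-L,L]$ nearest to $\zeta$. Choose an admissible $a$ with $|a-\mu-\zeta'/u|\le1/L$, and let $f_t$ be a stationary evolution of slope $a$. By \eqref{eq:gain}, and then by parts (a) and (b) of Lemma~\ref{lm:geodesic},
\begin{align*}
Q(y,s;x,s+u)&\ge f_{s+u}(x)-f_s(y)-\tO(u/L)\\
&\ge az+v(a)u-\Lambda\min(|z-au|+1,L)^{1/2}-\tO(u^{1/3}).
\end{align*}
W.o.p.\ this holds for all admissible $a$ at once. If $|\zeta|\le L$, then $|z-au|\le u/L$, and \eqref{eq:parabola} gives the lower bound $\zeta^2/(2u)-\tO(u^{1/3})$ for the reduced cost. If $|\zeta|>L$, it gives $(1-o(1))L^2/(2u)-\tO(u^{1/3})$, because $L^2/u\ge\Lambda^6L^{1/2}$. Since $\dist(\zeta,L\Z)\le L/2$, this is again sufficient. \qed

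\end{document}
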